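# A compact $G_2$-manifold with exponentially many rigid associative rational homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed simply connected manifold with holonomy $G_2$ that contains infinitely many pairwise disjoint, embedded, rigid associative rational homology spheres. They represent infinitely many homology classes, and their number grows at least exponentially with volume. The whole family persists under small perturbations of the $G_2$-structure.

## 1. Introduction

The infinitesimal deformations of a closed associative submanifold form the kernel of a twisted Dirac operator. This is due to McLean [Mc], and to Akbulut–Salur [AS, Theorem 6] for general $G_2$-structures. The submanifold is *rigid* if this kernel vanishes.

The operator has index zero, so one hopes to count associatives. Akbulut and Salur proposed coupling them to Seiberg–Witten equations, and Doan–Walpuski [DW] developed a counting proposal of this kind. The superpotentials of Harvey–Moore [HM] and Joyce [J2] are built from sums over rigid associative rational homology spheres. A basic question is whether such a sum can have infinitely many terms.

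The best previous results known to me are these.

* Corti–Haskins–Nordström–Pacini [CHNP] constructed the first rigid associatives in compact manifolds with holonomy $G_2$. Bera [Be] constructed rigid associatives diffeomorphic to $S^3$, $\mathbb{RP}^3$ and $\mathbb{RP}^3\#\mathbb{RP}^3$. Dwivedi–Platt–Walpuski [DPW] constructed associatives in generalised Kummer constructions. For a fixed metric, each of these constructions guarantees only finitely many.
* Braun, Del Zotto, Halverson, Larfors, Morrison and Schäfer-Nameki [B+] conjectured, from string duality, that certain twisted connected sums contain infinitely many associative spheres.
* Acharya–Braun–Svanes–Valandro [ABSV] found infinitely many associatives in a singular $G_2$-orbifold.

**Theorem A.** *There are a closed simply connected 7-manifold $X$, a torsion-free $G_2$-structure $\varphi_*$ on $X$ with holonomy $G_2$, a $C^3$-neighbourhood $\mathcal U$ of $\varphi_*$ in the space of all $G_2$-structures, and constants $c,V_0>0$ with the following property.*

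*Every $\varphi\in\mathcal U$ has a family of pairwise disjoint, embedded, rigid associative submanifolds $Y\cong\mathbb{RP}^3\#\mathbb{RP}^3$ with*
$$\#\{Y:\operatorname{vol}Y\le V\}\ \ge\ e^{cV}\qquad\text{for all }V\ge V_0 .$$
*If $d\varphi=0$, they represent infinitely many homology classes. Moreover, for each large $V$, some single class then contains at least $e^{cV/2}$ of those with volume at most $V$.*

To my knowledge, this is the first smooth compact manifold with holonomy $G_2$ shown to contain infinitely many rigid associatives, or associatives in infinitely many homology classes. It establishes the phenomenon predicted in [B+] on an open set of moduli, though not on the particular manifolds considered there. It also shows that the unsigned sum $\sum_Y e^{-x\operatorname{vol}Y}$ diverges for $0<x<c$. I do not compute the signs of the contributions to the superpotential.

The proof has three new ingredients.

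1. In a Joyce–Karigiannis resolution [JK], the closed orbits in a hyperbolic set of a certain 3-dimensional flow all give rigid associatives *for one and the same metric* (§4).
2. This requires an error $o(t)$ for the metric at gluing scale $t$, whereas [JK] gives $O(t^{1/18})$. We prove $O(t^{3/2})$ near the exceptional set (§3).
3. We construct a $G_2$-orbifold for which the flow has a reversible horseshoe (§§5–6). The transversality comes from the interchange of the two circles in a twisted connected sum.

The idea that associatives follow gradient lines in an adiabatic limit is due to Donaldson–Scaduto [DS]; see also [DPW, Li]. Improved gluing estimates in related settings were obtained by other methods in [P, Ma].

## 2. Results quoted from the gluing theory

### 2.1. Joyce's existence theorem

We use [J1, Theorem 11.6.1] in the form stated in [JK, §2.3]. Fix $\alpha,K>0$. Let $\varphi$ be a closed $G_2$-structure on a closed manifold, let $\psi$ be a closed 4-form, and put $\beta=\varphi-*\psi$. Suppose that $\operatorname{inj}\ge t/K$, that $|\mathrm{Rm}|\le Kt^{-2}$, and that
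$$\|\beta\|_{C^0}\le Kt^\alpha,\qquad \|\beta\|_{L^2}\le Kt^{7/2+\alpha},\qquad \|d^*\beta\|_{L^{14}}\le Kt^{-1/2+\alpha}.$$
If $t$ is small enough, depending on $\alpha$ and $K$, then there is a torsion-free $G_2$-structure $\varphi+\zeta$ with $\zeta$ exact and $\|\zeta\|_{C^0}\le Ct^\alpha$.

The solution satisfies
$$d^*\zeta=d^*\big(\beta+q(\zeta)\big),\tag{1}$$
where $q$ is a universal pointwise expression: a term bilinear in $(\beta,\zeta)$ plus a smooth term vanishing to second order in $\zeta$ [J1, Theorem 10.3.7, §§11.6–11.8]. It is the limit of a canonical iteration, so it inherits the symmetries of $(\varphi,\psi)$.

### 2.2. The Eguchi–Hanson bundle

Let $L^3$ be the fixed locus of an involution of a compact torsion-free $G_2$-manifold, with normal bundle $\nu$. Let $\lambda$ be a nowhere vanishing harmonic 1-form on $L$, *defined up to sign*. This twisting is allowed by [JK, §§6.5–6.6]. The integral curves of the line field $\mathbb R\lambda^\sharp$ are called *leaves*.

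Cross product with $\lambda^\sharp/|\lambda|$ is a complex structure on $\nu$, up to sign. Blowing up the fibres of $\nu/\pm1$ gives a bundle $\pi:P\to L$. Each fibre $P_x$ is the Eguchi–Hanson space, with its standard metric multiplied by $|\lambda_x|$. The exceptional spheres $Q_x$ form a subbundle $Q$.

The structure group of $P$ is a compact group of isometries of the standard Eguchi–Hanson space. It preserves the radius function $\varrho$, which vanishes on the exceptional sphere. Fix a connection with this structure group. With $\mathcal V$ the vertical tangent bundle, define
$$\mathsf A_t:TP\to\pi^*TL\oplus\mathcal V,\qquad (\text{hor},\text{vert})\mapsto(\text{hor},\,t\cdot\text{vert}).$$

The target carries the $G_2$-form $\Phi_0=\mathrm{vol}_L-\sum e^i\wedge\omega_i$. Over $x$, this is the product structure on $T_xL\times P_x$. The sphere $Q_x$ is holomorphic for the complex structure determined by $\lambda_x$. Hence
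$$\mathbb R\lambda_x^\sharp\oplus T_yQ_x\ \text{ is }\Phi_0\text{-associative for all }y\in Q_x.\tag{2}$$

For a 3-form $\varphi=\mathsf A_t^*\Phi$ on $\{\varrho\le1\}$, set
$$[\varphi]_t=\max_{|a|+|b|\le2,\ |c|\le1}\ \sup\big|(t\partial_x)^a\,\partial_y^b\,\partial_{x,y}^c(\Phi-\Phi_0)\big|.$$
Here we use finitely many fixed bundle charts, with base coordinates $x$ and fibre coordinates $y$. The important point is that one derivative along $L$ carries no factor of $t$.

### 2.3. The glued forms

Joyce and Karigiannis replace a neighbourhood of $L$ in the quotient orbifold by a region $\{t\varrho\lesssim1\}\subset P$. They construct closed forms $\varphi_t,\psi_t$ that equal the orbifold forms outside $\{\varrho\le Ct^{-4/5}\}$. We use the following consequences of their formulas and estimates [JK, §§4–6], with $\beta_t=\varphi_t-*\psi_t$.

**(R1)** $|\varphi_t-\mathsf A_t^*\Phi_0|\le Ct(1+\varrho)$.

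**(R2)** On each compact subset of $P$, for small $t$, the forms $(\mathsf A_t^{-1})^*\varphi_t$ and $(\mathsf A_t^{-1})^*\psi_t$ are polynomials in $t$ with smooth coefficients, and $|\beta_t|=O(t^2)$. In particular $[\varphi_t]_t=O(t)$, and $t^k|\nabla^k\beta_t|=O(t^2)$ on such a subset.

**(R3)** For a fixed small $\eta>0$, on $\{\varrho\le Ct^{-4/5}\}$,
$$|\beta_t|\le C\big(t^{16/9}\,\mathbf 1_{\{\varrho\le Ct^{-1/9}\}}+t^2(1+\varrho)^{-2+\eta}+t^{16/5}\big).$$

**(R4)** The hypotheses of §2.1 hold with $\alpha=1/18$.

The construction is local near $L$. Its auxiliary data are connections, corrections to the exponential map, and correction forms. These are chosen successively from affine spaces, so they can be averaged over a finite symmetry group of $(L,\pm\lambda)$ acting on the ambient $G_2$-manifold. If that group acts freely on $P$, we may divide by it. We may also treat several disjoint singular strata at once. None of this affects (R1)–(R4).

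Write $\tilde\varphi_t=\varphi_t+\zeta$ for the resulting torsion-free structure on the closed resolved manifold.

## 3. A sharper estimate

**Proposition 1.** *On $\{\varrho\le1\}$ we have $t^k|\nabla^k\zeta|\le C_kt^{3/2}$ for all $k$. Consequently $[\tilde\varphi_t]_t=O(t^{1/2})$.*

*Proof.* We use a Campanato iteration to show that the $L^2$ norm of $\zeta$ cannot concentrate along $L$.

For $x\in L$ and $t\le\rho\le\rho_0$, put
$$B_\rho=\{p\in P:\operatorname{dist}(\pi p,x)<\rho,\ t\varrho(p)<\rho\},\qquad E(\rho)=\|\zeta\|_{L^2(B_\rho)}.$$
The squares of the three terms in (R3) have fibre integrals $O(t^{64/9})$, $O(t^{8-8\eta/5})$ and $O(t^{36/5})$. Therefore
$$\|\beta_t\|_{L^2(B_\rho)}\le Ct^{32/9}\rho^{3/2},\qquad \|\beta_t\|_{L^2}\le Ct^{32/9}.\tag{3}$$
Since $\zeta$ is exact, (1) gives $\|\zeta\|_{L^2}^2=\langle\zeta,\beta_t+q(\zeta)\rangle$. Also $|q(\zeta)|\le Ct^{1/18}|\zeta|$. Thus $\|\zeta\|_{L^2}\le Ct^{32/9}$.

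Radial parallel transport identifies $B_\rho$ with a product domain in the complete Riemannian product $\mathcal Z=\mathbb R^3\times(P_x,t^2g_{P_x})$. By (R1), the two metrics on $B_\rho$ differ by $O(\rho)$. Equation (1) says $d*(\zeta-\beta_t-q(\zeta))=0$, which involves the metric only through $*$. So in the product metric it becomes
$$d\zeta=0,\qquad d^*(\zeta-\beta')=0,\qquad |\beta'|\le C|\beta_t|+C(\rho+t^{1/18})|\zeta|.$$

Let $\zeta_1$ be the orthogonal projection of $\mathbf 1_{B_\rho}\beta'$ onto the closure of $d\Omega_c^2(\mathcal Z)$ in $L^2(\mathcal Z)$. Then $\|\zeta_1\|_{L^2}\le\|\beta'\|_{L^2(B_\rho)}$, and $\zeta_2=\zeta-\zeta_1$ is closed and coclosed on $B_\rho$.

The Hodge Laplacian of a product is the sum of those of the factors. So for a cutoff function $\chi$ supported in $B_\rho$,
$$\|\nabla_{\mathbb R^3}(\chi\zeta_2)\|_{L^2}\le\|(d+d^*)(\chi\zeta_2)\|_{L^2}=\big\||d\chi|\,\zeta_2\big\|_{L^2}.$$
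The derivatives of $\zeta_2$ along $\mathbb R^3$ are again closed and coclosed. Hence
$$\|\nabla^k_{\mathbb R^3}\zeta_2\|_{L^2(B_{\rho/2})}\le C\rho^{-k}\|\zeta_2\|_{L^2(B_\rho)}\qquad(k\le2).$$
Now apply the Sobolev embedding $H^2\subset C^0$ in three dimensions, for functions with values in $L^2$ of the fibre. For $\theta\le\frac12$ it gives
$$\|\zeta_2\|_{L^2(B_{\theta\rho})}\le C\theta^{3/2}\|\zeta_2\|_{L^2(B_\rho)}.$$
Together with (3), this yields
$$E(\theta\rho)\le C_0\big(\theta^{3/2}+\rho_0+t^{1/18}\big)E(\rho)+Ct^{32/9}\rho^{3/2}.$$

Choose $\theta$, and then $\rho_0$ and $t$, so small that the coefficient of $E(\rho)$ is at most $\frac12\theta^{13/9}$. Iterating from $\rho_0$ gives $E(\rho)\le Ct^{32/9}\rho^{13/9}$ for $t\le\rho\le\rho_0$. In particular $E(4t)\le Ct^5$. So the root mean square of $\zeta$ on $B_{4t}$ is $O(t^{5-7/2})=O(t^{3/2})$.

By (R2), the metrics rescaled by $t^{-2}$ have uniformly bounded geometry on $B_{4t}$. There the system consisting of $d\zeta=0$ and (1) is a perturbation of $(d+d^*)\zeta=d^*\beta_t$ with uniformly small leading coefficients. Interior $L^p$ estimates, followed by Schauder estimates, give $t^k|\nabla^k\zeta|\le C_k(t^{3/2}+t^2)$.

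The one unscaled derivative in $[\,\cdot\,]_t$ costs a factor $t^{-1}$, which gives the last assertion. ∎

## 4. Associatives over a hyperbolic set

On the double cover $\hat L=\{(x,\mu):\mu=\pm\lambda_x\}$, the vector field $\mu^\sharp$ defines a flow. A compact union of leaves $\Lambda\subset L$ is *hyperbolic* if its preimage is a hyperbolic set of this flow.

**Theorem B.** *Let $\Lambda$ be hyperbolic. There are $\epsilon_0,C>0$ such that the following holds whenever $\epsilon:=t+[\varphi]_t<\epsilon_0$.*

*Every closed leaf $\gamma\subset\Lambda$ determines an embedded rigid $\varphi$-associative $Y_\gamma\subset\{\varrho<1\}$, diffeomorphic to $Q|_\gamma\cong S^1\times S^2$, with*
$$C^{-1}t^2\operatorname{length}\gamma\le\operatorname{vol}Y_\gamma\le Ct^2\operatorname{length}\gamma .$$
*Distinct leaves give disjoint associatives. The embeddings $Q|_\gamma\to P$ are equivariant under symmetries of the data.*

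By Proposition 1, this applies to $\tilde\varphi_t$ for all small $t$. All constants in the proof are independent of the leaf and of $t$.

### Step 1. The equation

Let $\gamma:\mathbb R\to\Lambda$ be a leaf parametrised by arclength $s$. A parallel normal frame gives coordinates $(s,\xi)\mapsto\exp_{\gamma(s)}\xi$, with $\xi\in\mathbb R^2$ small. Nearby leaves solve an equation
$$\xi'=\mathcal X(s,\xi)=B(s)\xi+O(|\xi|^2).$$
Hyperbolicity gives a uniform exponential dichotomy for the linear part. So for each bounded continuous $g$, the equation $\xi'-B\xi=g$ has a unique bounded solution, and
$$\|\xi\|_{C^0}\le C\|g\|_{C^0}.\tag{4}$$

Trivialise $P$ by parallel transport, first along $\gamma$ and then along the normal geodesics. Let $\mathfrak n\to S^2$ be the normal bundle of the exceptional sphere. A section $u=(w,v)$ of $\mathbb R^2\oplus\mathfrak n$ over $\mathbb R\times S^2$ defines a map to $P$:
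$$i_u(\sigma,y)=\big(s=t\sigma,\ \ \xi=t\,w(\sigma,y),\ \ \exp_yv(\sigma,y)\big).$$
Fix a Hölder exponent $\alpha\in(0,1)$. Using the standard metric on $\mathbb R\times S^2$, set
$$\|u\|=t\|w\|_{C^0}+\|v\|_{C^0}+\|\nabla u\|_{C^{0,\alpha}}.$$
If $\|u\|$ is small, then $i_u$ is an immersion.

The associator of a 3-plane is orthogonal to that plane. So, near $u=0$, the immersion $i_u$ is associative exactly when the $\mathbb R^2\oplus\mathfrak n$ component of its associator vanishes. We evaluate the associator of $\Phi=(\mathsf A_t^{-1})^*\varphi$ on the image of an oriented orthonormal frame under $t^{-1}\mathsf A_t\,di_u$. This gives an equation
$$F(u):=f(t\sigma,y,tw,v,\nabla u)=0 .$$

The frame $t^{-1}\mathsf A_t\,di_u$ depends smoothly on $(s,y,\xi,v,\nabla u)$, with uniformly bounded derivatives. Its only further dependence on $t$ is an $O(t)$ connection term. Let $f_0$ be the function obtained by dropping that term and replacing $\Phi$ by $\Phi_0$. Let $\mathcal L$ be the linearisation at $u=0$ of the operator defined by $f_0$. We compose $f$ and $f_0$ with a bundle isomorphism so that the coefficient of $\partial_\sigma u$ in $\mathcal L$ is the identity.

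We have
$$DF(u)\dot u=f_\xi\cdot t\dot w+f_v\cdot\dot v+f_{\nabla u}\cdot\nabla\dot u .$$
By the definition of $[\varphi]_t$, the three coefficients differ in $C^{0,\alpha}$ from those of $\mathcal L$ by $O(\epsilon+\|u\|)$. The unscaled derivative in $[\varphi]_t$ is what controls $f_\xi$. Thus
$$\|F(0)\|_{C^{0,\alpha}}\le C\epsilon,\qquad \|(DF(u)-\mathcal L)\dot u\|_{C^{0,\alpha}}\le C(\epsilon+\|u\|)\|\dot u\|.\tag{5}$$

### Step 2. Uniform invertibility

At $\xi=0$ and fixed $s$, the function $f_0$ defines the associative equation for graphs over $\mathbb R\times Q_x$ in $T_xL\times P_x$, where $x=\gamma(s)$. Its normalised linearisation is McLean's operator $\partial_\sigma+D_s$.

Here $D_s$ is a self-adjoint elliptic operator on $Q_x$. Its kernel consists of the holomorphic normal fields of $Q_x\subset\mathbb C\times P_x$; see [Be, §4]. The normal bundle is $\mathcal O\oplus\mathcal O(-2)$, so the kernel consists of the constant sections of $\mathbb R^2$. The operators $D_s$ lie in a compact family. Choose $\mu>0$ such that all their nonzero eigenvalues have absolute value at least $2\mu$.

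By (2), $f_0$ vanishes when $v=0$, $\partial_\sigma w=\mathcal X(s,\xi)$, and all other derivatives of $u$ are zero. Differentiating this identity in $\xi$ gives the remaining coefficient of $\mathcal L$:
$$\mathcal Lu=\partial_\sigma u+D_{t\sigma}u-t\,B(t\sigma)w .$$

Write $u=w_0(\sigma)+u^\perp$, where $w_0$ is the average of $w$ over $S^2$. The operator $\mathcal L$ preserves this splitting.

On the first summand, substitute $\xi(s)=tw_0(s/t)$. Then $\mathcal L$ becomes $\xi'-B\xi$, which by (4) has an inverse bounded uniformly for $\|\cdot\|$.

On the second summand, $\|\cdot\|$ is uniformly equivalent to the $C^{1,\alpha}$ norm. Each frozen operator $\partial_\sigma+D_s$ is an isomorphism $C^{1,\alpha}\to C^{0,\alpha}$ there, with uniformly bounded inverse, because of the spectral gap. Patch these inverses using cutoffs on $\sigma$-intervals of length $t^{-1/2}$. The derivatives of the cutoffs and the variation of the coefficients on each interval are $O(t^{1/2})$. We obtain left and right inverses up to errors of norm $O(t^{1/2})$.

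Hence $\mathcal L$ is invertible for small $t$, with $\|\mathcal L^{-1}\|\le C$.

### Step 3. Existence and rigidity

By (5), the map $u\mapsto u-\mathcal L^{-1}F(u)$ is a contraction of a fixed small ball. Its unique fixed point satisfies $\|u\|\le C\epsilon$, and is smooth by elliptic regularity.

The norm and the associative condition do not depend on the chosen frames or on the direction of $\gamma$. Uniqueness therefore gives equivariance. In particular, for a closed leaf, $i_u$ descends to an associative immersion of $Q|_\gamma$. The volume bounds follow from the bound on $\|u\|$.

By (5), $DF(u)$ is invertible. An infinitesimal deformation of the closed associative lifts to a bounded element of $\ker DF(u)$, so it vanishes. This proves rigidity.

### Step 4. Embeddedness and disjointness

Long leaves come arbitrarily close to one another, so this step does not follow from the bound on $\|u\|$ alone.

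Suppose the cylinder over a leaf $\tilde\gamma$ passes through the point $i_u(0,y_0)$ of the cylinder over $\gamma$. We allow it to be another branch of the same cylinder. Put $\rho=\sqrt\epsilon$.

As long as $\tilde\gamma$ stays within $2\rho$ of $\gamma$, it is a graph over $\gamma$ with slope $O(\rho)$. The change between the two coordinate systems is a bundle map that acts on the fibres by isometries and has bounded derivatives. Since $\epsilon\ll\rho$, the second cylinder therefore continues as the graph of a solution $u'=(w',v')$ of $F=0$ over $I\times S^2$, with $\|u'\|\le C\rho$ there. Here $I\ni0$ is the maximal closed interval on which $t|w'|\le\rho$.

**Claim.** *If $\epsilon$ is small, then $z=u'-u$ vanishes identically.*

Suppose this fails along a sequence with $\epsilon\to0$. Let $m(\sigma)=\max_y|z(\sigma,y)|$. This function is bounded and $C\rho$-Lipschitz, and $m(0)\le C\rho$ because $z(0,y_0)=0$. Choose $\sigma_*\in I$ maximising $e^{-\mu|\sigma|}m(\sigma)$.

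At a finite endpoint of $I$ we have $m\ge\rho/2t$. So within distance $c/t$ of that endpoint, for a fixed small $c>0$, we have $m\ge\rho/4t$ and $|m'|/m\le Ct<\mu$. That region does not contain $0$, and on it $e^{-\mu|\sigma|}m$ strictly increases towards $0$. Thus $\sigma_*$ has distance at least $c/t$ from the endpoints of $I$.

The sections $\hat z(\sigma,y)=z(\sigma+\sigma_*,y)/m(\sigma_*)$ satisfy
$$\max_y|\hat z(0,y)|=1,\qquad|\hat z|\le e^{\mu(|\sigma+\sigma_*|-|\sigma_*|)}\le e^{\mu|\sigma|}.\tag{6}$$
Subtracting $F(u)=0$ from $F(u')=0$ gives a linear equation for $z$. Its coefficients differ from those of $\partial_\sigma+D_{t\sigma}$ by $O(\rho)$ in $C^{0,\alpha}$. By Schauder estimates, a subsequence of the $\hat z$ converges locally to a solution of a frozen equation $(\partial_\sigma+D)\hat z=0$ on $\mathbb R\times S^2$.

Expand the limit in eigensections of $D$. By (6), it is a constant of norm one. If $\sigma_*$ stays bounded, the limit has a zero, since $z(0,y_0)=0$. If $\sigma_*\to\pm\infty$, then (6) bounds the limit by $e^{\pm\mu\sigma}$. Both cases are impossible, which proves the claim.

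It follows that $I=\mathbb R$. Hence $\tilde\gamma$ is a graph $\xi(s)$ over the whole of $\gamma$, with $|\xi|\le C\epsilon$. By (4), $\|\xi\|_{C^0}\le C\|\xi\|_{C^0}^2$, so $\xi=0$.

The two leaves are therefore equal, and the two preimages of the intersection point lie over one arc of length $O(\epsilon)$. Over such an arc $i_u$ is injective, so the two preimages coincide. ∎

## 5. A twisted connected sum with dihedral symmetry

### 5.1. The K3 surface

**Lemma 2.** *There is a hyperkähler K3 surface $(S,\omega_1,\omega_2,\omega_3)$ with isometries $r$ of order 4 and $h$ of order 2, satisfying $hrh=r^{-1}$, such that the following hold with $\iota=r^2$.*

1. *We have $r^*(\omega_1,\omega_2,\omega_3)=(\omega_2,\omega_1,-\omega_3)$. The map $h$ preserves each $\omega_i$, and $r^{-1}h$ has a fixed point.*
2. *In the complex structure with Kähler form $\omega_1$, the surface $S$ is a quartic in $\mathbb P^3$ with hyperplane class $[\omega_1]$. Each of $\iota,h,h\iota$ is induced by an involution of $\mathbb P^3$ whose fixed set is two lines. Each line meets $S$ transversally in four points.*
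3. *The map $h$ interchanges the two lines $\ell_1,\ell_2$ fixed by $\iota$. The map $r$ fixes two points of $S\cap\ell_1$ and interchanges the other two.*

*Proof.* **Construction and (1).** Let $\mathcal H\subset\mathbb H$ be the Hurwitz order and $\mathbb T=\mathbb H/\mathcal H$. The dual lattice of $\mathcal H$ is the two-sided ideal $\mathfrak p=(1+i)\mathcal H$, which consists of the integer vectors with even coordinate sum. Also $\mathcal H/\mathfrak p=\mathbb F_4$.

For imaginary $u$, put $\Omega_u(x,y)=\langle ux,y\rangle$. This form is integral if $u\in\mathfrak p$. Since $\mathbb T$ has volume $\frac12$, we have $\Omega_u\cdot\Omega_{u'}=\langle u,u'\rangle$.

Let $S$ be the Kummer surface of $\mathbb T$ for the complex structure given by left multiplication by $k$. It has exceptional curves $E_p$ for $p\in\mathbb T[2]$. We use these standard facts [BHPV, Chapter VIII].

* The natural map $H^2(\mathbb T;\mathbb Z)\to H^2(S;\mathbb Z)$, written $u\mapsto\bar u$, doubles the intersection form. Its image is the orthogonal complement of the $E_p$.
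* The sum of the $E_p$ over an affine hyperplane of $\mathbb T[2]$ is divisible by 2.

The forms $2\Omega_{i-j}$ and $2\Omega_{i+j}$ descend to the real and imaginary parts $\omega_1,\omega_2$ of a holomorphic 2-form on $S$. Their classes are $\bar\Omega_{i\mp j}$, of square 4. For a small irrational $\delta_0>0$, let $\omega_3$ be the Ricci-flat Kähler form of square 4 whose class is proportional to $\bar\Omega_{2k}-\delta_0\sum E_p$.

Define
$$r(x)=ix+\tfrac12,\qquad h(x)=xi .$$
On $S$, the map $r$ is antiholomorphic and $h$ is holomorphic. The map $\iota=r^2$ is translation by $\tau=(1+i)/2$. The group relations and the action on $\omega_1,\omega_2$ follow by direct calculation. The action on $\omega_3$ follows from uniqueness in Yau's theorem. In the same way, translations by $\mathbb T[2]$ preserve all three forms. Finally, $r^{-1}h=hr$ is the map $x\mapsto ixi+i/2$, which fixes $i/4+\mathbb Cj$.

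**(2).** By Saint-Donat [SD], the ample class $[\omega_1]$ is very ample unless some integral class $E$ satisfies
$$E^2=0,\qquad E\cdot\omega_2=E\cdot\omega_3=0,\qquad E\cdot\omega_1=m\in\{1,2\}.$$
Suppose such a class exists. Write $E=\frac12\bar u+\frac12\sum a_pE_p$, with $u$ and the $a_p$ integral.

Since $\delta_0$ is irrational, $u\cdot\Omega_k=0$. Also $u\cdot\Omega_{i+j}=0$ and $u\cdot\Omega_{i-j}=m$. So the self-dual part of $u$ is $\frac m2\Omega_{i-j}$, and
$$\sum a_p^2=u^2\le m^2/2\le2 .$$
If some $a_p$ is nonzero, there is an affine hyperplane containing exactly one such $p$. Half the sum of its exceptional curves then has intersection number $\pm\frac12$ with $E$, which is impossible.

Thus $E=\bar u_0$ with $u_0$ integral, and necessarily $u_0\cdot\Omega_{i-j}=1$. But then $u_0\cdot\Omega_{i+k}=\frac12$, although $\Omega_{i+k}$ is integral. This contradiction shows that $S$ is a quartic.

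Each of $\iota,h,h\iota$ is a symplectic involution, so it has exactly eight fixed points. The induced involution of $\mathbb P^3$ cannot fix a plane. It therefore fixes two lines, and each must meet $S$ in four distinct points.

**(3).** The fixed points of $\iota$ are $x_n=(1+i)/4+n/2$, where $n\in\mathcal H/2\mathcal H$ and $n$ is identified with $n+1+i$. They form four pairs $F_e$, indexed by the class $e$ of $n$ in $\mathbb F_4$. We compute
$$r(x_n)=x_{in},\qquad h(x_n)=x_{ni-1}.$$
So $r$ fixes $F_0$ and $F_1$ pointwise, and interchanges the two points in each of the other two pairs. Also $h(F_0)=F_1$.

Give $\mathcal O_S(1)$ the unitary connection with Chern form $\omega_1$. Lift the translations by $\tau$ and by $n/2$ to automorphisms preserving this connection. Their commutator is the holonomy around a generic parallelogram with sides $\tau$ and $n/2$. This equals
$$\exp\big(\pm2\pi\sqrt{-1}\cdot2\Omega_{i-j}(\tau,n/2)\big)=(-1)^{\langle-1+i-j+k,\;n\rangle}.$$
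Translation by $n/2$ preserves each of $\ell_1,\ell_2$ if this sign is $+1$, and interchanges them otherwise.

The sign is $+1$ for $n\in\mathfrak p$ and $-1$ for $n=1$. Hence each pair $F_e$ lies on one line, and $F_0,F_1$ lie on different lines. Both assertions follow. ∎

### 5.2. The building block

Lift $\iota$ and $h$ to linear involutions of $\mathbb C^4$. By Lemma 2(3), the lifts anticommute. In particular, $\iota$ interchanges the two lines of $h$, and also the two lines of $h\iota$.

The equation $f_0$ of $S$ is invariant under both lifts, since an anti-invariant quartic would contain the fixed lines. The invariant quartics have no common zero, since they include the squares of a simultaneous eigenbasis of the quadrics.

Choose a generic invariant quartic $f_1$. The curve $\{f_0=f_1=0\}$ is smooth and misses all six lines. Let $Z$ be the blow-up of $\mathbb P^3$ along it, and put $W=Z\setminus S$.

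By [Ko, HHN], in the form of [CHNP, §3], $W$ is simply connected and has an asymptotically cylindrical Calabi–Yau structure. The product $G_2$-form on $S^1_\theta\times W$ converges exponentially, with all derivatives, to
$$\varphi_\infty=d\theta\wedge ds\wedge d\vartheta+d\theta\wedge\omega_1+d\vartheta\wedge\omega_2+ds\wedge\omega_3 .$$
From now on $s$ is the cylindrical coordinate, defined by $f_0/f_1=e^{-s-\sqrt{-1}\vartheta}$. Both circles have length $2\pi$.

We use the Kähler class $\mathcal O(1,1)$ on $Z\subset\mathbb P^3\times\mathbb P^1$ and an equivariant trivialisation near $S$. By the uniqueness theorem of [HHN], the structure is invariant under $\iota$ and $h$.

### 5.3. The gluing

The map
$$G(s,\theta,\vartheta,x)=(2T-s,\vartheta,\theta,rx)$$
preserves $\varphi_\infty$ on the collar $|s-T|<1$, and $G^2=\iota$.

Take two copies of $S^1\times W$, truncated at $s=T+1$. Write $x_\pm$ for the two copies of a point $x$. Define $M$ by identifying $x_+$ with $(Gx)_-$ on the collar. Then $M$ is simply connected, by van Kampen's theorem.

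The formulas
$$\kappa(x_+)=x_-,\quad\kappa(x_-)=(\iota x)_+,\qquad h(x_+)=(hx)_+,\quad h(x_-)=(h\iota x)_-$$
define an action on $M$ of the dihedral group $\Gamma$ of order 8, with $\kappa^2=\iota$. On the collar, in the $+$ coordinates, $\kappa=G^{-1}$.

Cut off invariant primitives of the exponentially small terms in the 3-form and the 4-form on $T-2\le s\le T-1$. For large $T$, Kovalev's theorem [Ko] gives a torsion-free $G_2$-structure on $M$. On each piece it is $O(e^{-\delta T})$-close to the product structure in every $C^k$, for some $\delta>0$. It can be taken $\Gamma$-invariant: apply §2.1 with $t=e^{-\delta'T}$ for small $\delta'>0$, and then elliptic regularity. Below, $\delta$ may decrease from line to line.

The fixed sets are as follows.

* $\operatorname{Fix}\iota=L\sqcup hL$. Here $L$ consists of two copies of $S^1\times\Sigma$, where $\Sigma=\ell_1\setminus S$, joined along four necks. The end $p$ of the $+$ copy is joined to the end $r(p)$ of the $-$ copy.
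* The map $\kappa$ preserves $L$. Its fixed set in $L$ consists of the circles $\{s=T,\ \theta=\vartheta\}$ in the two necks with $r(p)=p$.
* The four noncentral involutions interchange $L$ and $hL$. Any two distinct involutions of $\Gamma$ generate a subgroup containing $\iota$ and a noncentral involution. Hence the fixed sets of the five involutions are pairwise disjoint.
* $(\operatorname{Fix}h)/\iota$ consists of two products of $S^1$ with a four-punctured sphere, joined along four necks.
* $\operatorname{Fix}(\kappa h)=\{s=T,\ \theta=\vartheta\}\times\operatorname{Fix}(r^{-1}h)$, which is nonempty.

## 6. Harmonic forms and a horseshoe

### 6.1. Gluing harmonic forms

Let $b_j,c_j$ be real numbers with $\sum b_j=\sum c_j=0$. A four-punctured sphere carries a harmonic 1-form that is exponentially asymptotic to $b_j\,d\vartheta+c_j\,ds$ at the $j$th puncture. It is the real part of a meromorphic differential with simple poles.

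**Lemma 3.** *Consider $L$ or $(\operatorname{Fix}h)/\iota$. Let $a\ne0$, and let $\alpha_+,\alpha_-$ be such forms on the two punctured spheres. Suppose the limits of $a\,d\theta+\alpha_+$ and $a\,d\theta+\alpha_-$ agree up to sign on each neck.*

*Then for large $T$ there is a nowhere vanishing harmonic form $\lambda$, defined up to sign, that is $O(e^{-\delta T})$-close to these forms in every $C^k$. It inherits the symmetries of the data.*

*Proof.* On each end, $\alpha_\pm$ differs from its limit by the differential of an exponentially decaying function. Cutting off these functions gives a closed form $\lambda^0$, defined up to sign, with $d^*\lambda^0=O(e^{-\delta T})$.

On the associated double cover, solve $\Delta f=-d^*\lambda^0$ and put $\lambda=\lambda^0+df$. This cover has bounded geometry and volume $O(T)$. By Cheeger's inequality, its first positive eigenvalue is at least $cT^{-2}$. Hence $df=O(e^{-\delta T})$ in $L^2$, and then in $C^k$.

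Uniqueness of $df$ gives equivariance, including under the deck transformation. The form does not vanish because $a\neq0$. ∎

### 6.2. Choice of the form on $L$

Let $p_1,p_2$ be the punctures of $\Sigma$ fixed by $r$, and let $p_3,p_4$ be the other two. Choose a coordinate $z$ on $\ell_1$ with $p_1=\infty$ and $p_2=0$. Label the other two so that $|p_4|\le|p_3|$.

Let $\alpha$ be the harmonic form with
$$(b_j)=a(-1,-1,1,1),\qquad(c_j)=(1,-1,-\varepsilon,\varepsilon).$$
The flow of $\alpha^\sharp$ enters $\Sigma$ through $p_2,p_3$ and leaves through $p_1,p_4$.

**Lemma 4.** *For suitable $a,\varepsilon>0$, the flow of $\alpha^\sharp$ has hyperbolic saddles $q,q'$ with separatrices*
$$p_2\to q\to p_4,\qquad p_3\to q'\to p_1 .$$

*Proof.* All the $c_j$ are nonzero, so the conclusion is an open condition on $a$. It therefore suffices to treat $a=0$. Then
$$\alpha=d\Big(\log|z|+\varepsilon\log\Big|\frac{z-p_3}{z-p_4}\Big|\Big).$$
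The unparametrised gradient lines depend only on the conformal structure. For small $\varepsilon$ there are exactly two critical points. They are nondegenerate saddles, $q'$ near $p_3$ and $q$ near $p_4$.

Since $|p_4|\le|p_3|$, some simple closed curve transverse to the radial field separates $\{0,p_4\}$ from $\{p_3,\infty\}$. For small $\varepsilon$, the flow crosses this curve into the disc containing $p_3$, $q'$ and $\infty$. So the unstable separatrices of $q'$ end at $\infty$.

Some trajectory from $p_3$ ends at $q'$. Otherwise all of them would end at $\infty$, and together with their endpoints they would form a closed surface inside a disc.

The same argument in the complementary disc, with time reversed, gives the separatrices of $q$. ∎

Fix such $a$ and $\varepsilon$, and use $a\,d\theta+\alpha$ on both pieces of $L$. We have
$$G^*(a\,d\theta+b\,d\vartheta+c\,ds)=b\,d\theta+a\,d\vartheta-c\,ds .$$
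So the limits agree with sign $-$ on necks 1 and 2, and with sign $+$ on the other two necks. Lemma 3 gives a form $\lambda$ on $L$, and $\kappa$ preserves $\pm\lambda$. On necks 1 and 2, each local branch satisfies
$$\kappa^*\lambda=-\lambda.\tag{7}$$

### 6.3. The horseshoe

**Proposition 5.** *For large $T$ there are a $\kappa$-invariant hyperbolic set $\Lambda\subset L$ and a constant $C$ with the following property. For every $m\ge1$, the set $\Lambda$ contains at least $4^m/2$ closed leaves of length at most $Cm$ on which $\kappa$ acts as a reflection.*

*Proof.* The circles $S^1\times\{q\}$ and $S^1\times\{q'\}$ are hyperbolic closed orbits of $a\partial_\theta+\alpha^\sharp$. They persist for large $T$. Let $O\subset\hat L$ be the continuation of the first in the $+$ piece, and $O'$ the continuation of the second in the $-$ piece. In both cases we use the sheet on which $\lambda$ is close to $a\,d\theta+\alpha$.

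*Invariant manifolds in the necks.* We claim that each separatrix in Lemma 4 gives a branch of a stable or unstable manifold that meets the middle torus $\{s=T\}$ of the corresponding neck in a circle. This circle is homologous to the $\theta$-circle of its own piece, and its tangent lines make an angle less than $\pi/8$ with $\partial_\theta$.

To see this, fix a large $s_0$. For the model flow, the invariant manifold is the product of $S^1$ and the separatrix, so it meets $\{s=s_0\}$ in a $\theta$-circle. Compact parts of invariant manifolds depend $C^1$-continuously on the vector field. So the actual intersection converges in $C^1$ to that circle as $T\to\infty$.

On $s_0\le s\le T$, the vector field is $a\partial_\theta+b_j\partial_\vartheta+c_j\partial_s+O(e^{-\delta s})$ in $C^1$, with $c_j\ne0$. By Gronwall's inequality, the transition map between the two tori has derivative $\mathrm{Id}+O(e^{-\delta s_0})$, uniformly in $T$. This proves the claim.

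*A transverse cycle.* Consider the neck joining $p_4$ in the $+$ piece to $p_3$ in the $-$ piece. The gluing interchanges $\theta$ and $\vartheta$. So the circles cut out by $W^u(O)$ and $W^s(O')$ have intersection number $\pm1$ and are transverse. This gives a transverse connecting orbit $O\to O'$.

The involution $R(x,\mu)=(\kappa x,-\kappa_*\mu)$ of $\hat L$ reverses the flow. By (7), it preserves each lift of the middle tori of necks 1 and 2, and acts there by $(\theta,\vartheta)\mapsto(\vartheta,\theta)$.

In neck 1, the circle cut out by $W^u(O')$ meets the diagonal at some point $e$. Its image under $R$ lies in $W^s(RO')$, and crosses it transversally at $e$. This gives an $R$-invariant transverse connection $O'\to RO'$. In the same way, neck 2 gives an $R$-invariant transverse connection $RO\to O$.

We obtain an $R$-invariant transverse heteroclinic cycle
$$O\to O'\to RO'\to RO\to O .$$

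*Symmetric closed orbits.* We now use the standard Birkhoff–Smale construction [FH, Chapters 5–6]. The cycle is a compact hyperbolic set. So is the maximal invariant set $\hat\Lambda$ in a small closed $R$-invariant neighbourhood of it.

Choose an $R$-symmetric system of cross-sections, including a small disc $\Delta$ about $e$ in the middle torus. Fix a large integer $n_0$. By the shadowing lemma, each sequence $\mathbf n\in\{n_0,n_0+1\}^{\mathbb Z}$ determines a unique point $x(\mathbf n)\in\Delta\cap\hat\Lambda$ whose orbit follows the cycle and makes $n_k$ turns on its $k$th visit to one of the four closed orbits. The point $x(\mathbf n)$ lies between visits 0 and 1.

The coding is injective. By uniqueness, $Rx(\mathbf n)=x\big((n_{1-k})_k\big)$, and a sequence of period $4m$ gives a closed orbit of length at most $Cm$.

There are $4^m$ sequences with $n_{k+4m}=n_k=n_{1-k}$. They give distinct $\kappa$-fixed points of $L$, lying on closed leaves of length at most $Cm$. By (7), $\kappa$ acts on each such leaf as a reflection. So each leaf contains at most two of these points. Take $\Lambda$ to be the image of $\hat\Lambda$ in $L$. ∎

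## 7. Proof of Theorem A

**Resolution data.** Fix a large $T$. The conjugacy classes of involutions in $\Gamma$ are represented by $\iota$, $h$ and $\kappa h$. On each fixed set we choose a nowhere vanishing harmonic form, defined up to sign and invariant under the centraliser.

* On $L$, take the form of §6.2, and transport it to $hL$.
* On $(\operatorname{Fix}h)/\iota$, apply Lemma 3 with $c_j=0$ and $(b_j)=a(-1,-1,1,1)$ on both pieces, indexing the ends by the necks. Pull the result back to $\operatorname{Fix}h$.
* On $\operatorname{Fix}(\kappa h)$, the metric is exponentially close to a fixed product of a circle and a surface. Take the harmonic representative of $[d\theta]$.

**The manifold $X$.** Let $g$ be one of these involutions, with centraliser $C(g)$. Near the image of $\operatorname{Fix}g$, the orbifold $M/\Gamma$ is the quotient of $\nu/\pm1$ by $C(g)/\langle g\rangle$. We check that this group acts freely on the Eguchi–Hanson bundle $P$.

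For $g\ne\iota$, it already acts freely on the base. For $g=\iota$, only $\kappa$ needs checking. Let $x\in L$ be fixed by $\kappa$. On $\nu_x$ we have $\kappa^2=-1$, so $\kappa$ fixes no nonzero point of $\nu_x/\pm1$. By (7), $\kappa$ is antilinear for the complex structure defined by $\lambda_x$. An antilinear isometry of $\mathbb C^2$ with square $-1$ acts antipodally on $Q_x=\mathbb P(\nu_x)$. So the action is free.

Section 2.3 now gives a smooth closed resolution $X$ of $M/\Gamma$, with torsion-free $G_2$-structures $\tilde\varphi_t$. It contains $U=\{\varrho\le1\}/\kappa$, where $\{\varrho\le1\}$ is taken in the bundle over $L$. We choose the connection of §2.2 to be $\kappa$-invariant.

**Holonomy.** By Armstrong's theorem [Ar], the quotient of a simply connected manifold by a finite group generated by elements with fixed points is simply connected. Also, replacing $\mathbb R^4/\pm1$ fibrewise by the Eguchi–Hanson space does not change the fundamental group.

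Thus the resolution $N$ of $M/\iota$ is simply connected. The group $\Gamma/\langle\iota\rangle$ acts on $N$. It is generated by $h$ and $\kappa h$, which both have fixed points. So the quotient and its resolution $X$ are simply connected. Hence $\tilde\varphi_t$ has holonomy $G_2$ [J1, Proposition 10.2.2].

**The associatives.** Let $\Lambda$ be as in Proposition 5, and let $\epsilon_0$ be the constant of Theorem B. By Proposition 1, we can fix $t$ with $t+[\tilde\varphi_t]_t<\epsilon_0$. Put $\varphi_*=\tilde\varphi_t$. Let $\mathcal U$ be the $C^3$-open set of $G_2$-structures $\varphi$ whose lift from $U$ satisfies $t+[\varphi]_t<\epsilon_0$.

Let $\varphi\in\mathcal U$, and let $\gamma$ be one of the leaves in Proposition 5. By Theorem B, $Y_\gamma$ is $\kappa$-invariant, and $Y_\gamma/\kappa\subset U$ is an embedded associative. It is rigid because its double cover is rigid. Distinct leaves give disjoint quotients.

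Each quotient is diffeomorphic to $(Q|_\gamma)/\kappa$. This is $[0,1]\times S^2$ with each boundary sphere divided by the antipodal map, which is $\mathbb{RP}^3\#\mathbb{RP}^3$.

For every $m$ we obtain at least $4^m/2$ of these associatives with volume at most $Ct^2m$. This gives the exponential lower bound, uniformly on $\mathcal U$.

**Homology classes.** A compact hyperbolic set contains only finitely many closed orbits of bounded length. So the volumes of our associatives are unbounded. If $d\varphi=0$, then $\operatorname{vol}Y=\langle[\varphi],[Y]\rangle$, so infinitely many homology classes occur.

Finally, a submanifold of volume at most $V$ has class of norm $O(V)$ in $H_3(X;\mathbb R)$. There are only $O(V^{b_3(X)})$ such integral classes. For large $V$, one of them therefore contains at least $e^{cV/2}$ of the associatives. ∎
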